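# The Rate Region of Two-Encoder Lossy Source Coding Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two encoders separately compress the components of a finite i.i.d. source pair, and a decoder reconstructs each component under its own distortion measure. Characterizing the achievable rates has been open since the work of Berger and Tung. We prove that no computable characterization exists: approximating the minimum sum rate within any fixed additive constant is as hard as the halting problem. This holds for strictly positive rational source distributions and 0/1-valued distortions. In particular, no single-letter formula with computable cardinality bounds describes the region.

## 1. Introduction

An *instance* $\mathcal I$ consists of a rational pmf on a finite set $\mathcal X_1\times\mathcal X_2$ and distortion measures $d_j:\mathcal X_j\times\hat{\mathcal X}_j\to\mathbb Q_{\ge0}$ with finite reconstruction alphabets. In a code of blocklength $n$, encoder $j$ maps $X_j^n$ to a message in $\mathcal M_j$, and the decoder reconstructs both sequences from both messages. The minimum sum rate is

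$$\mathsf R_{\mathcal I}(D)=\lim_{D'\downarrow D}\ \inf\Big\{\tfrac1n\log(|\mathcal M_1||\mathcal M_2|):\text{ both expected per-letter distortions are}\le D'\Big\},$$

where the infimum is over all codes of all blocklengths. Logarithms are natural, and $h$ is the binary entropy function.

### Previous results

Berger and Tung [1] gave the classical inner bound. Song, Cuff and Poor [2] rederive it with the likelihood encoder and note that the true region is unknown. The accepted goal for such a problem is a *computable characterization* [3], usually a single-letter formula with bounded auxiliary alphabets.

The region is known when both sources or one source must be recovered losslessly [4, 5], for quadratic Gaussian pairs [6], and under logarithmic loss [7]. Recently Chen, Sun and Xu [8] determined it at small distortions, for positive pmfs and distortion measures that vanish exactly on the diagonal. Wagner and Anantharam [9] gave a general outer bound. Wagner, Kelly and Altuğ [10] showed that the Berger–Tung bound is not tight. Shirani and Pradhan [11] improved it using quantizers of finite blocklength. These results leave open whether a better formula is tight.

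Earlier undecidability results concern exact feasibility for networks or entropy constraints of unbounded size [12, 13], or channels with memory [14]. They do not address approximation in a fixed memoryless network.

### New results

**Theorem 1.** There is an algorithm that, given a Turing machine $\mathsf M$ and an integer $G\ge1$, outputs an instance $\mathcal I$ and rationals $r$ and $D>0$ such that:

- if $\mathsf M$ halts, then $\mathsf R_{\mathcal I}(0)\le r$;
- if $\mathsf M$ does not halt, then $\mathsf R_{\mathcal I}(D)\ge r+G$.

The pmf of $\mathcal I$ is strictly positive, the distortions are $\{0,1\}$-valued, and every source letter has a zero-distortion reconstruction.

**Corollary 2.** Fix $G\ge 1$ and consider instances of this kind.

**(a)** No algorithm estimates $\mathsf R_{\mathcal I}(0)$ within $G$ nats. The same holds for $\mathsf R_{\mathcal I}(D)$ with a rational $D>0$ as input.

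**(b)** For every recursively enumerable family of true bounds "$\mathsf R_{\mathcal I}(0)\ge r'$" with $r'$ rational, there is an instance on which all the bounds in the family are loose by at least $G$.

**(c)** No computable function of $\mathcal I$ and $D>0$ bounds the blocklength needed to reach distortion $D$ at sum rate $\mathsf R_{\mathcal I}(0)+G$.

*Proof.* For (a), use Theorem 1 with gap $3G$ and note that $\mathsf R(D)\le\mathsf R(0)$. If (b) failed, searching the family for a bound above $r$ would recognize the non-halting machines. If (c) failed, then with gap $2G$ an exhaustive search over codes would decide halting. ∎

A single-letter formula with computable cardinality bounds minimizes a computable continuous function over a compact set of pmfs, cut out by non-strict inequalities between such functions. Subdividing the simplex enumerates lower bounds converging to this minimum. By (b), **no such formula gives the sum rate**, and neither does an $\ell$-letter formula with $\ell$ computable from the instance. Part (b) also covers all converses provable in any fixed sound, effectively axiomatized theory.

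The alphabets in Theorem 1 grow with $\mathsf M$. The theorem does not settle particular cases such as binary sources with Hamming distortion, and it does not exclude formulas with unbounded auxiliary alphabets (compare [15]).

### Idea of the proof

Suppose an encoder must mark a set of time indices containing all the ones of a sparse binary sequence. Marking extra indices lowers the entropy of the marked set. Suppose also that a second encoder, which sees a noisy copy, pays for marking differently. Long codes are then too sensitive to noise, a tension identified in [10, 11].

We set prices so that every nearly optimal strategy has essentially one form. It partitions the time indices into blocks of a prescribed size and marks each block containing a one. With several sequences, the code chooses several partitions of the same index set. A small perturbation of the source and the prices then measures how these partitions intersect. The resulting optimization over finite partitions is undecidable, by a theorem of Bowen, Chapman and Vidick [16]. That theorem and the Slepian–Wolf theorem are the only substantial results we use without proof.

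## 2. From the halting problem to partitions

A *nonlocal game* has a finite question set, an answer set $\mathbb F_2^{n_v}$ for each question $v$, a rational distribution $\mu$ on question pairs, and a set of rejected answer pairs for each question pair. A strategy $U$ consists of unitary representations $U_v$ of the groups $\mathbb F_2^{n_v}$ on a common finite-dimensional space $\mathcal H$. Put

$$P^v_a=2^{-n_v}\sum_\alpha(-1)^{a\cdot\alpha}U_v(\alpha),\qquad \operatorname{Loss}(U)=\sum_{u,v}\mu(u,v)\sum_{(a,b)\text{ rejected}}\operatorname{Tr}(P^u_aP^v_b).$$

Traces are unnormalized. We use the following part of [16, Theorem 1.1], which strengthens $\mathsf{MIP}^*=\mathsf{RE}$ [17].

**Theorem 3 (Bowen–Chapman–Vidick).** From $\mathsf M$ one can compute a nonlocal game with the following properties. If $\mathsf M$ halts, some strategy of positive dimension consisting of signed permutation matrices has loss $0$. Otherwise every strategy has loss at least $\frac12\dim\mathcal H$.

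A partition of a finite set $\Omega$ defines an orthogonal projection on $\mathbb C^\Omega$ by averaging over blocks.

**Proposition 4.** From $\mathsf M$ one can compute an integer $m$, sizes $\beta_1=1$ and $\beta_2,\dots,\beta_m\in\{2,4\}$, and a symmetric rational matrix $Q$, such that $\mathcal Q(E)=\sum_{s,s'}Q_{ss'}\operatorname{Tr}(E_sE_{s'})$ has the following properties.

**(a)** If $\mathsf M$ halts, there are $m$ partitions of a nonempty finite set, the $s$-th having all blocks of size $\beta_s$, whose projections satisfy $\mathcal Q(E)=0$.

**(b)** Otherwise $\mathcal Q(E)\ge\operatorname{Tr}E_1$ for all orthogonal projections $E_1,\dots,E_m$ on any finite-dimensional space.

*Proof.* Let $\Gamma_v=\mathbb F_2^{n_v}\oplus\{0,J\}$, where $J$ has order two. Let $\Gamma$ be the union of these groups, identified along $\{0,J\}$. Expand the loss as $\sum_{g,g'\in\Gamma}w_{gg'}\operatorname{Tr}(U_gU_{g'})$ with rational coefficients.

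A *label* is a pair $(g,x)$ with $g\in\Gamma$ and $0\ne x\in\mathbb F_2^2$. A *triangle* is a set of labels $\{(g,x),(g',y),(g+g',x+y)\}$ with $g,g'$ in one $\Gamma_v$ and $x\ne y$. Our projections are:

- $I=E_1$, of block size 1 (in part (b) it need not be the identity);
- $F_\gamma$ for each label $\gamma$, of block size 2;
- $F_\tau$ for each triangle $\tau$, of block size 4.

Put $V_\gamma=2F_\gamma-I$. Fix $x_0\ne0$ and write $V_g=V_{g,x_0}$. With Frobenius norms, define

$$\mathcal Q_0=\sum w_{gg'}\operatorname{Tr}\big((V_g-V_{g+J})V_{g'}\big)+\tfrac12\operatorname{Tr}(V_JV_0),$$

$$\mathcal R=\sum_\gamma\|F_\gamma-IF_\gamma\|^2+\sum_\tau\sum_{\gamma\in\tau}\|F_\tau-F_\gamma F_\tau\|^2+\sum_\tau\Big\|\sum_{\gamma\in\tau}F_\gamma-I-2F_\tau\Big\|^2.$$

Both are forms of the required kind, since $\|F-F'F\|^2=\operatorname{Tr}(FF)-\operatorname{Tr}(FF')$ for projections. Let $d=\operatorname{Tr}I$.

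Suppose that operators $(U_g)_{g\in\Gamma}$ represent each $\Gamma_v$ on the range of $I$. They preserve the $(-1)$-eigenspace $\mathcal H^-$ of $U_J$. Replacing each product $V_gV_{g'}$ in $\mathcal Q_0$ by $U_gU_{g'}$ gives

$$2\operatorname{Loss}(U|_{\mathcal H^-})+d/2-\dim\mathcal H^-.\tag{1}$$

*Part (a).* The perfect strategy permutes the set $\Omega_\pm$ of signed basis vectors. Let $J$ act by negation, and let $\Omega=\Omega_\pm\times\mathbb F_2^2$. A label $(g,x)$ acts by $g$ on the first factor and by translation by $x$ on the second. This is an involution without fixed points, and each triangle generates a freely acting group of order four. Take the orbit partitions.

Then $V_\gamma$ is the permutation matrix of $\gamma$, and $F_\tau=\frac14(I+\sum_{\gamma\in\tau}V_\gamma)$. Hence $\mathcal R=0$. Also $V_gV_{g'}=U_gU_{g'}$, where $U$ is the action on the first factor. The space $\mathcal H^-$ has dimension $d/2$ and carries four copies of the perfect strategy. So $\mathcal Q_0=0$ by (1).

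*Part (b).* Write $X\approx Y$ if $\|X-Y\|=O(\sqrt{\mathcal R})$, with a constant computable from the game. This relation is preserved by adjoints, sums, and multiplication by operators of bounded operator norm.

Take a triangle with projections $F_1,F_2,F_3,F_\tau$, and put $P_j=F_j-F_\tau$. Each of $P_1$, $P_2$ and $P_1+P_2\approx I-F_3$ is approximately idempotent. Hence $P_1P_2+P_2P_1\approx0$. Multiplying by $P_1$ on either side gives $P_1P_2\approx-P_1P_2P_1\approx P_2P_1$, so $P_1P_2\approx0$. Thus $F_1F_2\approx F_\tau$, and

$$V_1V_2\approx4F_\tau-2F_1-2F_2+I\approx V_3.$$

Let $x_0,y,z$ be the nonzero elements of $\mathbb F_2^2$, and put $\tilde U_g=V_gV_0$. For $g,g'\in\Gamma_v$,

$$V_gV_{g'}\approx V_gV_{g',y}V_{0,z}\approx V_{g+g',z}V_{0,z}\approx V_{g+g',z}V_{0,y}V_0\approx\tilde U_{g+g'}.$$

In particular $V_0$ approximately commutes with every $V_g$. Since $V_0^2\approx I$, we get $\tilde U_g\tilde U_{g'}\approx V_gV_{g'}$ for all $g,g'\in\Gamma$. So $\tilde U$ is an approximate representation of each $\Gamma_v$ by approximately Hermitian operators.

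To make it exact, take a basis of $\Gamma_v$ beginning with $J$, and process its elements $g$ in order. Compress $\tilde U_g$ to the range of $I$ and take the Hermitian part. Average it under conjugation by the group generated by the previously processed operators. Then apply the sign function, with $\operatorname{sgn}0=1$. Each step moves the operator by $O(\sqrt{\mathcal R})$, the last because $|\lambda-\operatorname{sgn}\lambda|\le|\lambda^2-1|$.

This yields exact representations, with the same $U_J$ for every $v$, such that $U_gU_{g'}\approx V_gV_{g'}$. The differences have rank $O(d+\mathcal R)$, because $\operatorname{Tr}F_\gamma\le d+\mathcal R$. By Theorem 3, the quantity (1) is at least $d/2$. Hence, for a computable integer $C$,

$$\mathcal Q_0\ge d/2-C\sqrt{\mathcal R(d+\mathcal R)}\ge d/4-(C^2+1)\mathcal R.$$

Take $\mathcal Q=4\mathcal Q_0+4(C^2+1)\mathcal R$. ∎

## 3. Three lemmas on sparse bits

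Fix the data $(m,\beta,Q)$ of Proposition 4. For a large integer $\Lambda$, set

$$\theta=\Lambda^{-m},\qquad\eta=\theta^3,\qquad k=\eta^{-3},\qquad p=k^{-4},\qquad k_s=\beta_sk.$$

Note that $\log k$ and $\log(1/p)$ are $O(\log\Lambda)$.

**Conventions for Sections 3 and 4.** Every implied constant is computable from $(m,\beta,Q)$. Every $o(1)$ is $O(\Lambda^{-c})$ for an absolute $c>0$. All estimates are uniform in the blocklength $n$ and the strategy. A sufficiently large $\Lambda$ can therefore be computed. We write $\operatorname{avg}$ for the average over $i\in[n]$, $\|\cdot\|$ for the $L^2$ norm of a random variable, and $\|\cdot\|_F$ for the Frobenius norm.

We often use integrality. If $u,v\in\{0,\pm1\}$ and $u',v'\in\mathbb Z$, then

$$|u-u'|\le(u-u')^2,\qquad|uv-u'v'|\le2(u-u')^2+2(v-v')^2.\tag{2}$$

In this section $\xi_1,\dots,\xi_n$ are i.i.d. Bernoulli$(p)$ variables on a finite probability space, which may carry other randomness. Put $\ell_R=\sum_{j\in R}\xi_j$.

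The first lemma is a sparse form of the Friedgut–Kalai–Naor theorem (see [18]). We include a proof.

**Lemma 5.** Let $f$ be $\{0,1\}$-valued, and let $f^\circ=\sum_jc_j(\xi_j-p)$ be its projection onto the span of the $\xi_j-p$. Then $\|f-\ell_R\|^2=O(\|f-f^\circ\|^2)$ for some $R\subseteq[n]$.

*Proof.* Put $\varepsilon=\|f-f^\circ\|^2$, so that $(\mathbb Ef)^2\le\varepsilon$. We may assume that $\varepsilon$ is below a small absolute constant, since otherwise $R=\emptyset$ works. We have $|c_j|\le1$. Let $z_j$ be a nearest integer to $c_j$. Since $f$ is integer-valued,

$$1-2\pi^2\varepsilon\le\big|\mathbb Ee^{2\pi if^\circ}\big|=\prod_j\big(1-4p(1-p)\sin^2\pi c_j\big)^{1/2}\le\exp\Big(-4p\sum_j(c_j-z_j)^2\Big).$$

Thus $p\sum(c_j-z_j)^2=O(\varepsilon)$. Also $p\sum|z_j|\le4p\sum c_j^2\le8\,\mathbb Ef\le8\sqrt\varepsilon$. Hence $u=\sum z_j\xi_j$ satisfies $\|f-u\|^2=O(\varepsilon)$.

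Let $R^\pm=\{j:z_j=\pm1\}$. Then $\frac12p|R^-|\le\mathbb P(u<0)\le\|f-u\|^2$. So $\|\ell_{R^-}\|^2=O(\varepsilon)$, and $R=R^+$ works. ∎

**Lemma 6.** Let $f\ge\xi_i$ be $\{0,1\}$-valued, let $W$ be independent of $\xi_i$, and let $z\ge1$. With $\omega=\sqrt p\log(e/p)=O(k^{-2}\log k)$,

$$H(\xi_i\mid f,W)\le p\log z+\frac{\mathbb E\operatorname{Var}(f\mid W)}z+\omega\,\mathbb Ef.$$

*Proof.* Condition on $W$, and let $M=\mathbb E[f\mid W]$. The entropy is $Mh(p/M)\le p\log(eM/p)$. If $M\le\sqrt p$, this is at most

$$p\log z+M/z\le p\log z+M(1-M)/z+\sqrt p\,M.$$

If $M>\sqrt p$, it is at most $p\log(e/p)\le\omega M$. ∎

We combine Lemma 6 with the chain rule in a random order. Give the indices independent uniform times in $[0,1]$. For any $W$, this gives

$$\tfrac1nH(\xi\mid W)=\operatorname{avg}\int_0^1\mathbb E_S\,H(\xi_i\mid W,\xi_S)\,dt,\tag{3}$$

where $S$ contains each $j\ne i$ independently with probability $t$. For $\kappa\ge2$ and $z(t)=1+\kappa(1-t)$,

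$$\int_0^1\log z\,dt=\log\kappa-1+O\Big(\frac{\log\kappa}\kappa\Big),\quad\int_0^1\frac{dt}z=\frac{\log(1+\kappa)}\kappa,\quad\int_0^1\frac{1-t^d}z\,dt\le\frac{\mathrm{Har}_d}\kappa.\tag{4}$$

Here $\mathrm{Har}_d=1+\frac12+\dots+\frac1d$ and $\mathrm{Har}_0=0$.

The next lemma turns near-maximal conditional entropy into an approximate projection.

**Lemma 7 (rigidity).** Let $\kappa\in\{k,2k,4k\}$. Let $F=(F_1,\dots,F_n)$ be $\{0,1\}$-valued variables with $F_i\ge\xi_i$, and let $R_1,\dots,R_n\subseteq[n]$. Put $r_i=|R_i|/\kappa$ and $\delta_i=\|F_i-\ell_{R_i}\|^2/(p\kappa)$. Suppose that

$$\operatorname{avg}\delta_i=O(\eta),\qquad\tfrac1nH(\xi\mid F)\ge p\big(\log\kappa-1+\operatorname{avg}r_i-O(\eta)\big).$$

Then the matrix $N_{ij}=\mathbf 1\{j\in R_i\}/\kappa$ satisfies $\|N\|_F^2=(1+o(1))n/\kappa$, and $\|N-E\|_F^2=o(n/k)$ for some orthogonal projection $E$.

*Proof.* **Step 1: a family of inequalities.** Since $H(\xi\mid F)\le nh(p)$, we have $\operatorname{avg}r_i=O(\log k)$. By (2), $\mathbb EF_i=p\kappa(r_i+O(\delta_i))$. So $\omega\operatorname{avg}\mathbb EF_i=O(p\eta)$.

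The predictor $\min(1,\ell_{R_i\cap S})$ differs from $F_i$ with probability at most $p|R_i\setminus S|+p\kappa\delta_i$. This bounds $\mathbb E\operatorname{Var}(F_i\mid\xi_S)$. For $i\notin S$, Lemma 6 gives

$$H(\xi_i\mid F_i,\xi_S)\le p\log z+p\,\frac{|R_i\setminus S|+\kappa\delta_i}z+\omega\,\mathbb EF_i.\tag{5}$$

For $i\in S$ the left side vanishes, so (5) still holds.

Fix $J\subseteq[n]$ and numbers $|u_i|\le\frac12$. Use $H(\xi\mid F)\le|J|h(p)+H(\xi\mid F,\xi_J)$ and expand the last term by (3). Apply (5) to $S\cup J$ with $z=1+\kappa(1-t)/(1-u_i)$, noting that

$$\mathbb E_S|R_i\setminus(S\cup J)|\le1+(1-t)|R_i\setminus J|.$$

Integrating by (4) and comparing with the hypothesis gives

$$\operatorname{avg}\Big[r_i+\log(1-u_i)-(1-u_i)\frac{|R_i\setminus J|}\kappa\Big]\le O\big((\eta+|J|/n)\log k\big).\tag{6}$$

**Step 2: three consequences.** Put $\zeta=\eta^{1/10}$, so that $\eta\log k=O(\zeta^8)$. Take $J=\emptyset$ and $u_i=\zeta^4\operatorname{sgn}(r_i-1)$ in (6). Since $\log(1-u)\ge-u-u^2$,

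$$\operatorname{avg}|r_i-1|=O(\zeta^4).\tag{7}$$

This proves the claim about $\|N\|_F$. Taking $u_i=0$ gives, for every $J$,

$$\operatorname{avg}|R_i\cap J|/\kappa=O\big((\eta+|J|/n)\log k\big).\tag{8}$$

Now repeat Step 1 with $J=\emptyset$ and $u_i=0$, making one change. For $t\le\zeta^4$, use

$$H(\xi_i\mid F,\xi_S)\le H(\xi_i\mid F_i)-I(\xi_i;F\mid F_i)$$

and apply (5) with the empty set. Apart from the subtracted term, this raises the integrand by at most $pt|R_i|/z\le2p\zeta^4r_i$. Hence $\zeta^4\operatorname{avg}I(\xi_i;F\mid F_i)=O(p\zeta^8)$.

Let $\tau_i$ be the total variation distance between the laws of $F$ given $\xi_i=1$ and given $F_i=1$. Since $\xi_i=1$ implies $F_i=1$, Pinsker's inequality gives $I(\xi_i;F\mid F_i)\ge2p\tau_i^2$. Thus $\operatorname{avg}\tau_i^2=O(\zeta^4)$.

**Step 3: approximate symmetry.** Call $i$ *good* if $\delta_i$, $|r_i-1|$ and $\tau_i$ are all at most $\zeta$. By Markov's inequality, only $O(\zeta^2n)$ indices are bad. Put $c_{ij}=\operatorname{Cov}(F_i,\xi_j)/(p(1-p))$. For good $i$, Bessel's inequality gives

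$$\sum_j\big(c_{ij}-\mathbf 1\{j\in R_i\}\big)^2\le2\zeta\kappa.\tag{9}$$

For good $i$ and $j$, (2) gives $\mathbb EF_iF_j=p|R_i\cap R_j|+O(\zeta p\kappa)$ and $\mathbb EF_j=p\kappa(1+O(\zeta))$. Also $c_{ij}=\mathbb P(F_i=1\mid\xi_j=1)+O(p\kappa)$. Since $\tau_j\le\zeta$,

$$c_{ij}=\mathbb P(F_i=1\mid F_j=1)+O(\zeta)=|R_i\cap R_j|/\kappa+O(\zeta).\tag{10}$$

For good $i$ let $\tilde R_i=\{j\in R_i:j\text{ is good and }i\in R_j\}$. For bad $i$ let $\tilde R_i=\emptyset$. We claim that

$$\sum_i|R_i\setminus\tilde R_i|=O(\zeta n\kappa).\tag{11}$$

Removed pairs $(i,j)$ with $i$ bad are bounded by (7), and those with $j$ bad by (8). For any other removed pair, $j\in R_i$, $i\notin R_j$, and $c_{ij}=c_{ji}+O(\zeta)$ by (10). So $|c_{ij}-1|\ge\frac13$ or $|c_{ji}|\ge\frac13$, and (9) bounds the number of such pairs.

**Step 4: approximate idempotence.** The matrix $\tilde N_{ij}=\mathbf 1\{j\in\tilde R_i\}/\kappa$ is symmetric and nonnegative, with row sums at most $1+\zeta$. So its operator norm is at most $1+\zeta$, and both $\operatorname{Tr}\tilde N^2$ and $\operatorname{Tr}\tilde N^4$ are at most $(1+O(\zeta))n/\kappa$. By (11) and (10), and then (9) with Cauchy–Schwarz,

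$$\kappa^3\operatorname{Tr}\tilde N^3=\sum_i\sum_{j\in\tilde R_i}|\tilde R_i\cap\tilde R_j|\ge\kappa\sum_i\sum_{j\in\tilde R_i}c_{ij}-O(\zeta n\kappa^2)\ge\big(1-O(\sqrt\zeta)\big)n\kappa^2.$$

Therefore $\|\tilde N^2-\tilde N\|_F^2=O(\sqrt\zeta\,n/\kappa)$. Round each eigenvalue $\lambda$ of $\tilde N$ to the nearer of $0$ and $1$, which moves it by at most $2|\lambda^2-\lambda|$. This gives $E$. Finally, $\|N-\tilde N\|_F^2=O(\zeta n/\kappa)$ by (11). ∎

## 4. An entropy game that tests partitions

An *entropy game* consists of a rational pmf $P$ on a finite set $\mathcal X\times\mathcal Y$, finite action sets $\mathcal A$ and $\mathcal B$, a nonempty set $\mathcal A(x)\subseteq\mathcal A$ of allowed actions for each $x$, and a rational cost $c(a,b)$.

A *strategy* is a pair of maps $X^n\mapsto A\in\mathcal A^n$ and $Y^n\mapsto B\in\mathcal B^n$ with $A_i\in\mathcal A(X_i)$ for every input. For i.i.d. pairs $(X_i,Y_i)\sim P$, its *value* is

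$$\tfrac1nH(A,B)+\operatorname{avg}\mathbb E\,c(A_i,B_i).$$

It is *$K$-local* if each $A_i$ and each $B_i$ depends on at most $K$ source letters.

**Proposition 8.** From $\mathsf M$ one can compute an entropy game, an integer $K$, and rationals $v$ and $\gamma>0$ with the following properties. If $\mathsf M$ halts, some $K$-local strategy has value at most $v$. Otherwise every strategy has value at least $v+\gamma$.

### 4.1 Construction

All four alphabets are $\{0,1\}^m$. We call the coordinates *types* and write them as superscripts. Action $a$ is allowed at $x$ if $a^s\ge x^s$ for all $s$. Let $P_X$ be the product Bernoulli$(p)$ law, and put

$$\chi_s(x)=\frac{x^s-p}{\sqrt{p(1-p)}},\qquad\epsilon_s=\frac{\Lambda^{s-m}}k\quad(0\le s\le m).$$

For $s\ge1$ put $\rho_s=(1-\epsilon_0)(1-\epsilon_s)$ and $\nu_s=1-\rho_s^2$. Then $\epsilon_s\le\nu_s\le4\epsilon_s\le4/k$.

Define a law $P_0$ as follows. Draw $X\sim P_X$. With probability $\epsilon_0$, let $Y$ be an independent copy. Otherwise obtain $Y$ from $X$ by resampling each bit $s$ independently with probability $\epsilon_s$. The source law is

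$$P(x,y)=P_0(x,y)+\eta\epsilon_0P_X(x)P_X(y)\sum_{s\ne s'}\chi_s(x)\chi_{s'}(y).$$

It is rational and symmetric, with both marginals $P_X$. It is nonnegative because $P_0\ge\epsilon_0P_X\otimes P_X$ and $\chi_s(x)\chi_{s'}(y)\ge-1$. The cost is

$$c(a,b)=\sum_s\frac1{k_s}\Big(\frac{a^s}4+\frac{3(a^s-b^s)^2}{4\nu_s}\Big)-\frac{\theta^2}2\sum_{s\ne s'}\frac{Q_{ss'}}{\beta_s\beta_{s'}}(a^s-b^s)(a^{s'}-b^{s'}).\tag{12}$$

Call the second part, including its sign, the *test term*. The squares have coefficients at least $3/64$, so for large $\Lambda$

$$c(a,b)\ge\sum_sa^s/(4k_s).\tag{13}$$

Write $\ell^s_R(x)=\sum_{j\in R}x_j^s$ and $\Delta^s_R=\ell_R^s(X^n)-\ell^s_R(Y^n)$. From the definition of $P$, for $s\ne s'$,

$$\mathbb E(\Delta_R^s)^2=\nu_sp|R|\,(1+O(1/k)),\qquad\mathbb E\,\Delta^s_R\Delta^{s'}_{R'}=-2\eta\epsilon_0p(1-p)|R\cap R'|.\tag{14}$$

Given sets $R_i^s$, define $(N_s)_{ij}=\mathbf 1\{j\in R^s_i\}/k_s$ and

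$$\Theta=\frac kn\sum_{s\ne s'}Q_{ss'}\operatorname{Tr}(N_sN_{s'}^{\top})=\operatorname{avg}\sum_{s\ne s'}\frac{Q_{ss'}|R_i^s\cap R_i^{s'}|}{k\beta_s\beta_{s'}}.$$

Put $Z^s_i=A_i^s-B_i^s-\Delta^s_{R_i^s}$. Since $\theta^2\epsilon_0=\eta/k$, equations (2) and (14) show that the average expected test term of any strategy is

$$\eta^2p(1-p)\,\Theta+O(\theta^2)\sum_s\operatorname{avg}\mathbb E(Z_i^s)^2.\tag{15}$$

Finally, put $v_0=\sum_sp\log\frac{e^2}{pk_s}$ and $Q_*=\sum_sQ_{ss}/\beta_s$.

### 4.2 If the machine halts

Take the partitions of $\Omega$ from Proposition 4(a), and use $\Omega\times[k]$ as the set of time indices. For $i=(w,j)$, let $R_i^s$ be the block of $w$ in the $s$-th partition, times $[k]$. It has $k_s$ elements. Let $A_i^s$ be the OR of the bits $X^s$ over $R_i^s$, and let $B_i^s$ be the OR of the bits $Y^s$ over $R_i^s$. This strategy is $K$-local with $K=4mk$.

There are $n/k_s$ blocks of type $s$, so

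$$\tfrac1nH(A)\le\sum_sh(pk_s)/k_s\le\sum_sp\log\frac e{pk_s}.$$

Since $|A_i^s-B_i^s|\le|\Delta^s_{R_i^s}|$, (14) gives $\mathbb P(A_i^s\ne B_i^s)\le\nu_spk_s(1+O(1/k))=O(p)$. Hence $\frac1nH(B\mid A)=O(p\log k/k)$, and each type contributes at most $p(1+O(1/k))$ to the expectation of the first sum in (12).

The OR differs from $\ell=\ell^s_{R^s_i}$ by $(\ell-1)_+$, whose mean square is at most $\mathbb E\,\ell(\ell-1)\le(pk_s)^2$. So $\mathbb E(Z_i^s)^2=O(p/k^2)$. Also $\Theta=\mathcal Q(E)/|\Omega|-Q_*=-Q_*$. Since $1/k=\eta^3$,

$$\text{value}\le v_0+\eta^2p\,\big(-Q_*+o(1)\big).\tag{16}$$

### 4.3 If the machine does not halt

We show that every strategy satisfies

$$\text{value}\ge v_0+\eta^2p\,\big(1-Q_*-o(1)\big).\tag{17}$$

We may assume that the value is at most $v_0+\eta^2p(1-Q_*)$, which is $O(p\log k)$. Put $\mu_i^s=\mathbb EA_i^s$. By (13),

$$\operatorname{avg}\mu_i^s=O(pk\log k).\tag{18}$$

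**Step 1: the noise operators.** Let $T$ and $T_0$ be the conditional expectation operators of $P^{\otimes n}$ and $P_0^{\otimes n}$ on $L^2(P_X^{\otimes n})$. Both are self-adjoint. Put $\mathcal E(u)=\|u\|^2-\|Tu\|^2$, and define $\mathcal E_0$ likewise from $T_0$. Expanding the square gives

$$\mathbb E\big(u(X^n)-u'(Y^n)\big)^2=\mathcal E(u)+\|u'-Tu\|^2.\tag{19}$$

For $U\subseteq[m]\times[n]$, let $\chi_U=\prod_{(s,j)\in U}\chi_s(x_j)$. These functions form an orthonormal basis, and we write $\hat u(U)$ for the coefficients. We have $T_0\chi_U=\lambda_U\chi_U$, where $\lambda_U$ has a factor $1-\epsilon_0$ for each time index used by $U$ and a factor $1-\epsilon_s$ for each $(s,j)\in U$.

We claim that, for all $u$,

$$|\mathcal E(u)-\mathcal E_0(u)|\le O(\eta)\,\mathcal E_0(u).\tag{20}$$

On mean-zero functions of one letter, the two single-letter operators differ by at most $m\eta\epsilon_0$ in norm, and both have norm at most $1-\epsilon_0/2$. Both $T$ and $T_0$ preserve the span of the $\chi_U$ that use exactly a given set of $d$ time indices. On that span,

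$$\|T^2-T_0^2\|_{\rm op}\le2dm\eta\epsilon_0(1-\epsilon_0/2)^{2d-1}=O(\eta)\min(1,d\epsilon_0),$$

while $1-\lambda_U^2\ge\frac12\min(1,d\epsilon_0)$. This proves (20).

**Step 2: rounding one output bit.** Fix $s$ and $i$. Write $f=A_i^s$, $g=B_i^s$ and $\mu=\mu_i^s$. Call $U$ *principal* if $U=\{(s,j)\}$ for some $j$. Let $f^\circ$ be the principal part of $f$, let $f^\perp=f-f^\circ$, and define the defect

$$\Phi=\Phi_i^s=\|f^\perp\|^2+\nu_s^{-1}\big(\mathcal E_0(f^\perp)+\|g-Tf\|^2\big).$$

Lemma 5 gives a set $R=R_i^s$ such that, with $\ell=\ell_R^s$, the integer-valued function $\varphi=f-\ell$ satisfies $\|\varphi\|^2=O(\|f^\perp\|^2)$. Now $\varphi$ and $f^\perp$ differ only in their constant and principal coefficients. Also $\mu^2\le\|f^\perp\|^2\le\mu$, and $\big|p|R|-\mu\big|\le\|\varphi\|^2$ by (2). Therefore

$$\|\varphi\|^2=O(\Phi),\qquad\mathcal E_0(\varphi)=O(\nu_s\Phi),\qquad p|R|=O(\mu),\qquad(p|R|)^2=O(\Phi).\tag{21}$$

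We need two estimates whose errors are *linear* in $\Phi$:

$$\mathcal E(f)=\mathcal E_0(f)+\nu_s\,O(\eta\Phi+\mu/k),\tag{22}$$

$$\mathbb E(Z_i^s)^2=\nu_s\,O(\Phi+\mu/k).\tag{23}$$

For (22), put $L=T_0^2-T^2$. Then

$$\mathcal E(f)-\mathcal E_0(f)=\langle\ell,L\ell\rangle+2\langle\varphi,L\ell\rangle+\langle\varphi,L\varphi\rangle.$$

The last term is $O(\eta\nu_s\Phi)$ by (20) and (21). On one letter, $T\chi_s=\rho_s\chi_s+\eta\epsilon_0\sum_{s'\ne s}\chi_{s'}$. Hence

$$L\ell=\sum_{s'}\alpha_{s'}\big(\ell^{s'}_R-p|R|\big),\qquad\alpha_{s'}=O(\eta\epsilon_0),\quad\alpha_s=O(\eta^2\epsilon_0^2).$$

So the first term is $O(\epsilon_0^2\mu)=O(\nu_s\mu/k)$. For the middle term, all integers $a\ge0$ and $b$ satisfy $a|b|\le b^2+a(a-1)$. Therefore

$$\big|\langle\varphi,\ell_R^{s'}-p|R|\rangle\big|\le\|\varphi\|^2+(p|R|)^2+p|R|\,\|\varphi\|^2=O(\Phi).$$

This proves (22).

For (23), note that $Z_i^s=\varphi(X^n)-(g-\ell)(Y^n)$. By (19), its mean square is $\mathcal E(\varphi)+\|(g-Tf)+(T\ell-\ell)\|^2$. Now use (20), (21) and $\|T\ell-\ell\|^2=O(\nu_s^2p|R|)$.

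**Step 3: the entropy gain.** Let $X^s=(X_j^s)_{j\le n}$ and $H_s=\frac1nH(X^s\mid A,X^1,\dots,X^{s-1})$. Since $A$ is a function of the source,

$$\tfrac1nH(A,B)\ge\tfrac1nH(A)=m\,h(p)-\sum_sH_s.\tag{24}$$

Expand $H_s$ by (3). In the $i$-th term, discard every action bit except $f=A_i^s$. Apply Lemma 6 with $W=(X^1,\dots,X^{s-1},X^s_S)$ and $z=1+k_s(1-t)$.

The expected conditional variance is the total weight $\hat f(U)^2$ of the sets $U$ that are not fully revealed by $W$. The sets containing $(s,i)$ have total weight at most $p$. Any other $U$ is never fully revealed if it contains a type greater than $s$. If it contains no such type, it is fully revealed with probability $t^{d(U)}$, where $d(U)$ counts its elements of type $s$. Accordingly, define

$$\psi(U)=\begin{cases}\log(1+k_s)&\text{if }U\text{ contains a type greater than }s,\\ \min\{\mathrm{Har}_{d(U)},\ \log(1+k_s)\}&\text{otherwise.}\end{cases}$$

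By (4) and (18),

$$H_s\le H_s^*+O(p\log^2k/k),\qquad H_s^*:=p(\log k_s-1)+\frac1{k_s}\operatorname{avg}\sum_U\psi(U)\widehat{A_i^s}(U)^2.\tag{25}$$

The error term is $o(\eta^2p)$.

**Step 4: the price exceeds the gain.** Put $w(U)=(1-\lambda_U^2)/\nu_s$. Principal sets have $w=\psi=1$. We claim that every other set satisfies

$$\tfrac14+\tfrac34w(U)-\psi(U)\ge\tfrac\theta{30}\big(1+w(U)\big).\tag{26}$$

With $d=d(U)$ we have $\lambda_U\le\rho_s^d$. So $w\ge(1-(1-\nu_s)^d)/\nu_s\ge0.99\min(d,\Lambda)$.

If $U$ contains a type greater than $s$, or if $d>\Lambda$, then $w\ge\Lambda/4$ while $\psi=O(\log\Lambda)$, and (26) holds. Three cases remain.

- If $d=0$, then $\psi=0$.
- If $d=1$, then $\psi=1$ and $U$ has a second element. So $\lambda_U\le\rho_s(1-\epsilon_1)$ and $w\ge1+\theta/8$.
- If $2\le d\le\Lambda$, then $\psi\le(d+1)/2$. The left side is at least $0.24w-0.25$, and $w\ge1.98$.

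Each case gives (26). Since $\mu=\sum_U\hat f(U)^2$, equations (19), (22) and (26) yield

$$\frac\mu4+\frac{3\,\mathbb E(A_i^s-B_i^s)^2}{4\nu_s}\ge\sum_U\psi(U)\hat f(U)^2+\frac\theta{30}\Phi-O(\eta\Phi+\mu/k).\tag{27}$$

**Step 5: conclusion.** By (18) and (21), $\Theta=O(\log k)$. Add the entropy bound (24) to the expected cost, which is estimated by (27), (15) and (23). The errors $O(\eta\Phi/k)$ and $O(\theta^2\Phi/k)$ are absorbed by the gain $\theta\Phi/(30k_s)$. The errors $O(\mu/k^2)$ average to $o(\eta^2p)$ by (18). Using $h(p)=p\log(e/p)+O(p^2)$, we obtain

$$\text{value}\ge v_0+\sum_s(H_s^*-H_s)+\frac\theta{200k}\sum_s\operatorname{avg}\Phi_i^s+\eta^2p\,\big(\Theta-o(1)\big).\tag{28}$$

By (25), each $H_s^*-H_s$ is at least $-o(\eta^2p)$. The assumed upper bound on the value therefore forces

$$\operatorname{avg}\Phi_i^s=O(pk\,\eta^2\theta^{-1}\log k)=O(\eta pk),\qquad H_s\ge H_s^*-O(\eta p).$$

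Moreover $\sum_U\psi(U)\hat f(U)^2\ge\|f^\circ\|^2\ge p|R|-O(\Phi)$. Hence

$$\tfrac1nH(X^s\mid A^s)\ge H_s\ge p\big(\log k_s-1+\operatorname{avg}|R_i^s|/k_s-O(\eta)\big).$$

Together with (21), this verifies the hypotheses of Lemma 7 for every type, with $\kappa=k_s$. We obtain projections $E_s$ with $\|N_s-E_s\|_F^2=o(n/k)$ and $\frac kn\operatorname{Tr}E_s=1/\beta_s+o(1)$. By Proposition 4(b),

$$\Theta=\tfrac kn\mathcal Q(E)-Q_*+o(1)\ge1-Q_*-o(1).$$

Substituting in (28) proves (17).

Choose $\Lambda$ so large that the $o(1)$ terms in (16) and (17) are at most $1/8$. Take a rational $v$ within $\eta^2p/8$ of $v_0+\eta^2p(\frac14-Q_*)$, and take $\gamma=\eta^2p/2$. This proves Proposition 8. ∎

## 5. From entropy games to source coding

In source coding the decoder sees both messages, and no distortion measure couples the two reconstructions. We simulate a game by attaching random tables to the source. Private tables force each encoder to commit to an action. Shared tables turn the cost into rate.

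**Proposition 9.** Given an entropy game, an integer $K$ and a rational $\delta>0$, one can compute an instance $\mathcal I$ of the kind in Theorem 1 and rationals $C$ and $D>0$ such that

$$\mathsf R_{\mathcal I}(0)\le C+V_K+\delta,\qquad\mathsf R_{\mathcal I}(D)\ge C+V-\delta.$$

Here $V$ is the infimum of the values of all strategies, and $V_K$ is the infimum over $K$-local strategies.

*Proof.* **Construction.** Let $W_{ab}$, $S_a$ and $S'_b$ be uniform on sets of sizes $N_{ab}$, $N_a$ and $N'_b$. These *tables* are independent of each other and of $(X,Y)$. Put

$$\mathrm{Row}_a=\big(S_a,(W_{ab})_b\big),\qquad\mathrm{Col}_b=\big(S'_b,(W_{ab})_a\big).$$

Fix a large integer $L_0$ and sizes with $|\log N_{ab}-L_0+c(a,b)|\le\delta/10$. For a large integer $L$, choose $N_a$ and $N'_b$ so that every row and column has entropy within $\delta/10$ of $L$. A row and a column share exactly one entry. So, with $C=2L-L_0$,

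$$\big|H(\mathrm{Row}_a,\mathrm{Col}_b)-C-c(a,b)\big|\le3\delta/10.\tag{29}$$

In this proof, implied constants are computable and independent of $L$, $D$ and the code. Thus $\log N_a$ and $\log N'_b$ are $L-O(1)$.

In the *clean* source, encoder 1 observes $X$ and all rows, and encoder 2 observes $Y$ and all columns. The tables are drawn afresh at each time. The first reconstruction names an action $a$ and a value for $\mathrm{Row}_a$. Its distortion is $0$ if $a\in\mathcal A(X)$ and the value is correct, and $1$ otherwise. The second names $b$ and a value for $\mathrm{Col}_b$. Its distortion is $0$ if the value is correct, and $1$ otherwise.

The source of $\mathcal I$ is obtained by replacing each encoder's letter, independently with probability $D$, by a uniform letter of its alphabet. Its pmf is strictly positive. We will choose $L$ large and then $D$ small.

**Upper bound.** Given a $K$-local strategy, the encoders compute $(A_i,\mathrm{Row}_{i,A_i})_{i\le n}$ and $(B_i,\mathrm{Col}_{i,B_i})_{i\le n}$. These are zero-distortion reconstructions. For the clean source, (29) bounds their joint entropy per letter by $C+\text{value}+3\delta/10$.

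The replacements change the outputs at a given time with probability at most $2(K+1)D$. By Fano's inequality, for computably small $D$ this adds at most $\delta/2$ to the entropy per letter. Apply the Slepian–Wolf theorem [4] to independent length-$n$ blocks. It conveys both outputs with vanishing error probability at any sum rate above their joint entropy.

**Lower bound.** Take a code for $\mathcal I$ with sum rate $\rho$ and both distortions at most $2D$. The encoders can simulate the replacements. Fixing that randomness gives a deterministic code for the clean source whose two distortions sum to at most $6D$. We may assume $\rho\le C+V=2L+O(1)$. Let $M_1,M_2$ be the messages, and let $\hat A_i,\hat B_i$ be the actions named by the decoder.

*Each encoder nearly determines its action.* Put $\Xi=(M_1,X^n,W^n)$ and $q_{i,a}=\max_\sigma\mathbb P(S_{i,a}=\sigma\mid\Xi)$. By independence of the tables and Fano's inequality,

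$$\log|\mathcal M_1|\ge I(S^n;\Xi)\ge\sum_{i,a}I(S_{i,a};\Xi)\ge\sum_{i,a}\big(\mathbb Eq_{i,a}\log N_a-\log2\big).$$

Define $q'_{i,b}$ symmetrically for encoder 2. Adding the two bounds gives

$$\operatorname{avg}\mathbb E\Big[\sum_aq_{i,a}+\sum_bq'_{i,b}\Big]\le2+O(1/L).\tag{30}$$

Let $\varepsilon_i$ be the expected first distortion at time $i$. Given $\Xi$, the decoder's output is independent of $S^n$. So $\mathbb Eq_{i,\hat A_i}\ge1-\varepsilon_i$.

Let $A_i$ maximize $q_{i,a}$ over $a\in\mathcal A(X_i)$. This is a function of encoder 1's observations. Pointwise,

$$\sum_aq_{i,a}\ge2q_{i,\hat A_i}-1+\mathbf 1\{\hat A_i\in\mathcal A(X_i),\ \hat A_i\ne A_i\}.$$

Hence $\mathbb P(\hat A_i\ne A_i)\le\mathbb E\sum_aq_{i,a}-1+3\varepsilon_i$. Define $B_i$ symmetrically, with all actions allowed. By (30),

$$\operatorname{avg}\mathbb P\big((\hat A_i,\hat B_i)\ne(A_i,B_i)\big)\le\varepsilon:=O(1/L)+18D.$$

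*The rate pays for the value.* Let $\mathcal T_i$ be all the tables at time $i$, let $\mathcal T=(\mathcal T_i)_{i\le n}$, and let $M=(M_1,M_2)$. Then

$$n\rho\ge H(M)\ge\sum_iI(M;\mathcal T_i)+H(M\mid\mathcal T).$$

Unless a reconstruction at time $i$ is wrong, $M$ determines row $\hat A_i$ and column $\hat B_i$ of $\mathcal T_i$. So (29) and Fano's inequality give

$$\operatorname{avg}I(M;\mathcal T_i)\ge C+\operatorname{avg}\mathbb E\,c(A_i,B_i)-3\delta/10-h(6D)-O(LD+\varepsilon).$$

Since $M$ determines $(\hat A,\hat B)$, Fano's inequality also gives

$$\tfrac1nH(M\mid\mathcal T)\ge\tfrac1nH(A,B\mid\mathcal T)-h(\varepsilon)-O(\varepsilon).$$

For each fixed value of $\mathcal T$, the pair $(A,B)$ is a strategy for the game, and $(X^n,Y^n)$ still has law $P^{\otimes n}$. Therefore

$$\rho\ge C+V-3\delta/10-h(6D)-h(\varepsilon)-O(LD+\varepsilon).$$

Choosing $L$ large and then $D$ small makes this at least $C+V-\delta$. ∎

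## 6. Proof of Theorem 1

Apply Proposition 9 to the game of Proposition 8, with $\delta=\gamma/4$. Put $r_0=C+v+\gamma/4$. If $\mathsf M$ halts, then $\mathsf R_{\mathcal I}(0)\le r_0$. Otherwise $\mathsf R_{\mathcal I}(D)\ge r_0+\gamma/2$.

To enlarge the gap, let $N=\lceil2G/\gamma\rceil$. Form an instance $\mathcal I'$ whose letters are $N$ independent letters of $\mathcal I$, with each distortion equal to the maximum over the $N$ components. The maximum lies between the average and $N$ times the average. Hence

$$\mathsf R_{\mathcal I'}(0)\le N\,\mathsf R_{\mathcal I}(0),\qquad\mathsf R_{\mathcal I'}(D)\ge N\,\mathsf R_{\mathcal I}(D).$$

The algorithm outputs $\mathcal I'$, $r=Nr_0$ and $D$. ∎
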